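\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks, linkcolor=blue, citecolor=blue}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Dbar}{\overline{\mathbb{D}}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Nbar}{\overline{N}}
\newcommand{\NN}{\mathcal{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{A Second Main Theorem and a Schwarz Lemma \\ for Almost Every Projective Hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove a second main theorem, with multiplicities ignored, for almost every hypersurface $X \subset \CP^n$ of degree $d$. Every entire curve not contained in $X$ satisfies
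$(d - C_0\, n \log d)\, T(r) \leq \Nbar(r,X)$
outside a set of radii of finite logarithmic measure, where $C_0$ is an absolute constant. In particular, the defect of $X$ is at most $C_0\, n (\log d)/d$. This is the bound conjectured by Griffiths, up to a factor $O(\log d)$. The theorem also holds for almost every union of hypersurfaces of prescribed degrees, including hyperplanes.

We deduce it from an inequality of Ahlfors type that is uniform over all holomorphic disks. As an application, we obtain a Schwarz lemma, with no curvature hypothesis, for disks that ramify over $X$. Consequently, branched covers of $\CP^n$ along $X$ are hyperbolic once $d$ is a large multiple of $n \log d$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $X$ be a hypersurface of degree $d$ in the K\"{a}hler manifold $(\CP^n, \omega)$. There are three classical ways of saying that holomorphic curves cannot avoid $X$:
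\begin{enumerate}[(1)]
\item A \emph{Picard theorem}: entire curves that miss $X$ are constant.
\item A \emph{Schwarz lemma}: disks that miss $X$, or meet it only with multiplicity, have bounded derivative.
\item A \emph{second main theorem}: every entire curve meets $X$ nearly as often as B\'{e}zout's theorem predicts.
\end{enumerate}
Broder, Iliashenko and Madnick \cite{BIM} introduced hyperbolicity notions of types (1) and (2) for calibrated manifolds, and derived them from negative curvature. These notions were developed further in \cite{IKM}, \cite{IP}. The model for their theory is the K\"{a}hler calibration, whose Smith immersions are the holomorphic curves. Among their examples are the generic hypersurfaces of large degree \cite{Siu}, \cite{Brotbek}, whose hyperbolicity is proved from genericity and not from a bound on sectional curvature. In this paper we stay with the K\"{a}hler calibration, and show that genericity yields (3), the quantitative statement behind both (1) and (2).

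Let $P = (P_1, \ldots, P_q)$ be homogeneous polynomials on $\C^{n+1}$ of degrees $d_1, \ldots, d_q \geq 1$. Put $X_j = \{P_j = 0\}$, $X = \bigcup X_j$ and $d = \sum d_j$. Normalize $\omega$ so that lines have area one. For a holomorphic curve $f$ not contained in $X$, let $\mu_f = f^*\omega$ be its area measure, and let $\nu_f$ be the sum over $j$ of the counting measures of the \emph{sets} $f^{-1}(X_j)$. Writing $\D_t = \{|z| < t\}$, the characteristic and reduced counting functions of an entire curve are
$$T_f(r) = \int_0^r \mu_f(\D_t)\,\frac{dt}{t}, \qquad \Nbar_f(r,X_j) = \int_1^r \#\big(f^{-1}(X_j) \cap \D_t\big)\,\frac{dt}{t}.$$

Griffiths \cite{Griffiths} conjectured that if $X$ has normal crossings and $f$ is Zariski dense, then $(d-n-1)T_f(r)$ is bounded, up to a small error, by the counting function of $X$ taken with multiplicities. In the stronger form that corresponds to the $abc$ conjecture \cite{Vojta}, the multiplicities are ignored. Our main result is the stronger inequality for almost every $X$, with $n+1$ replaced by $O(n \log d)$.

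\begin{thm}[Second Main Theorem] \label{thm:Main1}
There is an absolute constant $C_0$ with the following property. Fix $n \geq 1$ and $d_1, \ldots, d_q$ with $d \geq 2$. For Lebesgue almost every $P$, every non-constant holomorphic map $f \colon \C \to \CP^n$ whose image is not contained in $X$ satisfies
$$(d - C_0\, n \log d)\, T_f(r) \leq \sum_{j=1}^q \Nbar_f(r,X_j)$$
for all $r \geq 1$ outside a set of finite logarithmic measure. Consequently, the reduced defects $\Theta_f(X_j) = 1 - \limsup_{r \to \infty} \Nbar_f(r,X_j)/(d_j T_f(r))$ satisfy
$$\sum_{j=1}^q d_j\, \Theta_f(X_j) \leq C_0\, n \log d.$$
\end{thm}

The null set does not depend on $f$, and no growth or non-degeneracy condition is placed on $f$. In this generality, $C_0\, n \log d$ cannot be replaced by anything less than $2n$. Indeed, in an arrangement of at least $2n$ hyperplanes, take the line through two vertices that lie on no common hyperplane, and parametrize it by $e^z$ so as to omit them.

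We deduce Theorem \ref{thm:Main1} from an analog of Ahlfors' inequality for covering surfaces \cite{Ahlfors}.

\begin{thm}[Ahlfors inequality] \label{thm:Main2}
For almost every $P$, there is a constant $C_P$ such that every holomorphic map $f \colon \Dbar \to \CP^n$ of the closed unit disk, with image not contained in $X$, satisfies
$$(d - C_0\, n \log d)\, \mu_f(\D_\rho) \leq \nu_f(\D) + \mu_f(\D) + \frac{C_P}{(1-\rho)^2}, \qquad 0 < \rho < 1.$$
\end{thm}

Statements of types (1) and (2) then follow.

\begin{thm}[Schwarz Lemma] \label{thm:Main3}
Let $m_1, \ldots, m_q \in \{1,2,\ldots,\infty\}$ satisfy $\sum_j (1 - \frac{1}{m_j})\, d_j > 2C_0\, n \log d$. The following hold for almost every $P$.
\begin{enumerate}[(a)]
\item We have $\Vert df_0 \Vert \leq C_P$ for every holomorphic $f \colon \D \to \CP^n$ that, for each $j$, either lies in $X_j$ or meets it only with multiplicities $\geq m_j$.
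\item Let $\pi \colon M \to \CP^n$ be a finite branched cover by a compact K\"{a}hler manifold, such that all components of $\pi^*X_j$ have multiplicity $\geq m_j$ for each $j$. Then $M$ is Kobayashi hyperbolic (in the language of \cite{BIM}, it is $R_\omega$-hyperbolic).
\end{enumerate}
\end{thm}

For instance, (b) applies to the double cover branched along almost every hypersurface of even degree $d > 4C_0\, n \log d$.

We now compare Theorem \ref{thm:Main1} with earlier work. For hyperplanes, Cartan \cite{Cartan} obtained the coefficient $q-n-1$ with multiplicities truncated at $n$. When multiplicities are ignored, this leaves $(q-n-1)/n$. For hypersurfaces in general position, Eremenko--Sodin \cite{ES} and Ru \cite{Ru} bounded the unweighted sum of the ordinary defects by $2n$ and, for Zariski dense curves, by $n+1$. These bounds carry no information about a single hypersurface. For a general hypersurface of very large degree, Huynh--Vu--Xie \cite{HVX} and Brotbek--Deng \cite{BD} used jet differentials to bound $T_f$ by $\Nbar_f$ plus a small error, which gives $\Theta_f \leq 1 - \frac{1}{d}$. To our knowledge, for $n \geq 2$, no bound on the defect of a generic hypersurface that tends to zero as $d \to \infty$ was known. For algebraic curves, the corresponding inequality with coefficient $d-2n$ is due to Chen \cite{Chen} and Pacienza--Rousseau \cite{PR}.

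The closest work is the recent preprint \cite{KHC}. It proves Kobayashi hyperbolicity of almost every hypersurface of degree $d \geq 2n-2$, and of almost every complement in degree $d \geq 2n+1$; we refer to it for the range of $n$. Thus, the measure-theoretic approach to hyperbolicity appears there first, and for curves that omit $X$ its degree bound is better than ours. Our subject is the curves that do meet $X$. We use no result of \cite{KHC}.

Our proof has three steps. First, a disk that meets $X$ too rarely cannot follow most deformations of $X$ unless it moves exponentially fast (\S\ref{sec:Deform}). This is a quantitative form of the variational method of Clemens, Ein and Voisin \cite{Clemens}, \cite{Ein}, \cite{Voisin}, which was applied to holomorphic families of entire curves in \cite{DPP}, \cite{PR}. Second, a disk of characteristic $K$ is modelled by a polynomial system with only $O(Kn\log d)$ non-linear unknowns. A Sard lemma in the spirit of Yomdin \cite{Yomdin} then shows that the hypersurfaces admitting such a rigid disk form a set of exponentially small measure (\S\S\ref{sec:Sard}--\ref{sec:Local}). Third, a maximum principle and a theorem of Duval \cite{Duval} turn the resulting local estimate into Theorem \ref{thm:Main2} (\S\ref{sec:SMT}).

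We do not prove Griffiths' conjecture itself. The factor $\log d$ remains, and the exceptional set is only shown to have measure zero.

\subsection{Notation and conventions} \label{sub:Notation}

\begin{itemize}
\item We write $\D(z,r)$ for an open disk, and $\D = \D_1$. A map is holomorphic on a closed disk if it is holomorphic on a neighborhood of it.
\item The mean of a function $g$ over $\partial\D$ is $\langle g \rangle$. For a holomorphic, possibly vector-valued, $g$ on $\Dbar$ with $g(0) \neq 0$, we put $\NN(g) = \langle \log|g| \rangle - \log|g(0)| \geq 0$.
\item For non-empty $J \subset \{1, \ldots, q\}$, we put $d_J = \sum_{j \in J} d_j$ and $X_J = \bigcap_{j \in J} X_j$. We let $S_J$ be the space of tuples $(Q_j)_{j \in J}$ of forms of degrees $d_j$, with the monomials as an orthonormal basis.
\item If $U$ and $G$ are maps from a disk to $S_J$ and $\C^{n+1}$, then $U_j(G)$ is the function $z \mapsto U_j(z)(G(z))$, and $dU_j(G)$ is the differential of the form $U_j(z)$ at the point $G(z)$.
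\item The letter $C$ denotes absolute constants. Constants $C_P$, and the phrase ``$K$ large," may depend on $n$, the degrees and $P$, but never on a holomorphic curve.
\item We set
$$\eta = \lceil C_1 \log d \rceil, \qquad \tau = 18 \cdot 96^3\, n\eta, \qquad \sigma = 2\tau + 1,$$
where $C_1 \geq 12$ is an absolute constant fixed in Lemma \ref{lem:Flexible}. Thus $\eta \geq 8$. We choose $C_0$ afterwards, so that $\sigma + 3 \leq C_0\, n \log d$. The theorems are trivial unless $d > C_0\, n \log d$, which we assume from now on. In particular $d > \sigma$, and by enlarging $C_0$ we may assume that $d$ exceeds any given absolute constant.
\end{itemize}

\section{Preliminaries}

In \S\ref{sub:Char} and \S\ref{sub:Duval}, we recall the facts from value distribution theory that we need. In \S\ref{sub:Disk}, we prove two elementary approximation lemmas.

\subsection{Characteristic functions} \label{sub:Char}

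A holomorphic disk $f$ in $\CP^n$ has a holomorphic lift $F$ to $\C^{n+1} \setminus 0$. We will use characteristic and counting functions with arbitrary centers:
$$T(z,r) = \int \log^+ \frac{r}{|w-z|}\, d\mu_f(w), \qquad \Nbar(z,r) = \int \log^+ \frac{r}{|w-z|}\, d\nu_f(w).$$
By Jensen's formula, $T(0,1) = \NN(F)$, while for scalar $g$ the number $\NN(g)$ is the sum of $\log(1/|w|)$ over the zeros $w \in \D$ of $g$, with multiplicity. Define $h_j \colon \CP^n \to [0,\infty]$ by $h_j([x]) = \log^+ (|x|^{d_j}/|P_j(x)|)$. Since $|P_j(F)| \leq C_P|F|^{d_j}$, we have the first main theorem
\begin{equation} \label{eq:FMT}
\NN(P_j(F)) \leq d_j\, T(0,1) + h_j(f(0)) + C_P.
\end{equation}

We call $P \in S_J$ \emph{transverse} if for each unit vector $x \in \C^{n+1}$, the linear map
\begin{equation} \label{eq:Transverse}
\C^{n+1} \oplus \C^J \to \C^J, \qquad (v,t) \mapsto \big(dP_j(x)v + P_j(x)t_j\big)_{j \in J}
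\end{equation}
is onto. This says that the $X_j$ are smooth and cross normally. By Bertini's theorem, it holds for almost every $P$.

\subsection{The theorems of Brody and Duval} \label{sub:Duval}

Brody's lemma \cite{Brody} states that if $f_i \colon \D \to \CP^n$ are holomorphic and $\Vert (df_i)_0 \Vert \to \infty$, then a subsequence converges, after holomorphic reparametrization, to a non-constant entire curve with bounded derivative.

Now let $f_i \colon \Dbar \to \CP^n$ be holomorphic disks for which the ratio of boundary length to area tends to zero. A limit of the currents $(f_i)_*[\D]/\mu_{f_i}(\D)$ is called an \emph{Ahlfors current}.

\begin{thm}[Duval \cite{Duval}] \label{thm:Duval}
If an Ahlfors current gives positive mass to a compact set $Y$, then some non-constant entire curve meets $Y$ in a set of positive area. In particular, if $Y$ is algebraic, then $Y$ contains a non-constant entire curve.
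\end{thm}

\begin{lem} \label{lem:NoMass}
Let $Y \subset \CP^n$ be an algebraic set containing no non-constant entire curve, and let $0 < \epsilon < 1$. There are an open set $\mathcal{U} \supset Y$ and a constant $C_{Y,\epsilon}$ such that every holomorphic $f \colon \Dbar \to \CP^n$ satisfies
$$\mu_f\big(\Dbar_{1-\epsilon} \cap f^{-1}(\mathcal{U})\big) \leq \epsilon\, \mu_f(\D) + C_{Y,\epsilon}.$$
\end{lem}

\begin{proof}
Otherwise, choose $f_i$ violating the inequality for the $\frac{1}{i}$-neighborhood of $Y$ and the constant $i$. Then $\alpha_i = \mu_{f_i}(\D) \to \infty$. By the Cauchy--Schwarz inequality, there is $r_i \in (1-\epsilon,1)$ such that $f_i|_{\partial\D_{r_i}}$ has length at most $C\sqrt{\alpha_i/\epsilon}$. The area of $f_i|_{\D_{r_i}}$ lies between $\epsilon\alpha_i$ and $\alpha_i$. A subsequence of these disks therefore defines an Ahlfors current giving mass at least $\epsilon$ to $Y$. This contradicts Theorem \ref{thm:Duval}.
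\end{proof}

\subsection{Weights and interpolation} \label{sub:Disk}

\begin{defn}
Let $K > 0$. A continuous function $w$ on $\partial\D$ \emph{fits} a holomorphic map $g$ at level $K$ if $\log|g| \leq Kw$ on $\partial\D$ and $\langle Kw - \log|g| \rangle \leq K/d$.
\end{defn}

\begin{lem} \label{lem:Weights}
There is a finite set $\mathcal{W}$ of continuous functions $w \geq -d^{11}$ on $\partial\D$, depending only on $d$, with the following property. For every $K$, every (vector-valued) holomorphic $g$ on $\D_2$ with $|g| \leq e^{d^2K}$ and $|g(0)| \geq e^{-d^2K}$ is fit at level $K$ by some $w \in \mathcal{W}$.
\end{lem}

\begin{proof}
The function $\varphi = \frac{1}{K}\log|g|$ is subharmonic. Its mean $I(r)$ over $\partial\D_r$ is increasing, convex in $\log r$, and lies in $[-d^2,d^2]$. Let $\widetilde{\varphi}$ be the convolution of $\varphi$ with a standard radial mollifier of radius $d^{-4}$. Then $\varphi \leq \widetilde{\varphi}$, and
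$$\langle \widetilde{\varphi} - \varphi \rangle \leq I(1+d^{-4}) - I(1) \leq 3d^{-2} \leq \tfrac{1}{2d}.$$
Since $\Vert \varphi \Vert_{L^1(\D_2)} \leq Cd^2$, the functions $\widetilde{\varphi}|_{\partial\D}$ are bounded by $Cd^{10}$ and are uniformly Lipschitz. By the Arzel\`{a}--Ascoli theorem, finitely many $w$ suffice to arrange $\widetilde{\varphi} \leq w \leq \widetilde{\varphi} + \frac{1}{2d}$.
\end{proof}

\begin{lem} \label{lem:Hermite}
Let $g$ be (vector-valued) holomorphic on $\Dbar_4$, let $\Pi$ be a monic polynomial with zeros in $\Dbar_3$, and let $\ell \geq 1$. There is a polynomial $\widetilde{g}$ of degree less than $\deg\Pi + \ell$ such that $(g - \widetilde{g})/\Pi$ is holomorphic on $\D_4$ and is bounded by $2^{1-\ell}\max_{\Dbar_4}|g|$ on $\Dbar_2$.
\end{lem}

\begin{proof}
Interpolate $g$ at the zeros of $z^\ell\Pi(z)$. Hermite's remainder formula reads
$$\frac{g(z) - \widetilde{g}(z)}{\Pi(z)} = \frac{z^\ell}{2\pi i} \int_{|\zeta| = 4} \frac{g(\zeta)\, d\zeta}{\zeta^\ell\, \Pi(\zeta)(\zeta - z)},$$
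and $|\Pi| \geq 1$ on the contour.
\end{proof}

\section{Deformations of holomorphic disks} \label{sec:Deform}

In this section, we show that a disk that can follow most deformations of $P$ must meet $X$ often. The reader may think of $W_j$ below as the multiple part of the divisor of $P_j(G)$, and of $a_j$ as its reduced part. Equation (\ref{eq:Variation}) then says that the variation $-v_Q$ of $G$ preserves the multiple zeros, to first order, when $P$ moves in the direction $Q$.

\begin{prop} \label{prop:Rigid}
Let $P \in S_J$ be transverse. There are $\epsilon_P > 0$ and $C_P$ with the following property. Let $S_J = S' \oplus S''$ be an orthogonal splitting, and suppose given the following holomorphic maps on $\Dbar$:
\begin{itemize}
\item a map $G$ to $\C^{n+1} \setminus 0$, and maps $U, U^\sharp$ to $S_J$ with $|U - P|, |U^\sharp - P| \leq \epsilon_P$;
\item functions $W_j, a_j$ with $U^\sharp_j(G) = W_ja_j$ and $a_j(0) \neq 0$;
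\item maps $v_Q, b_Q, E_Q$ to $\C^{n+1}, \C^J, S_J$, depending linearly on $Q \in S'$, with $|E_Q| \leq \frac{1}{2}|Q|$ and
\begin{equation} \label{eq:Variation}
dU_j(G)\, v_Q + W_j\, b_{Q,j} = (Q + E_Q)_j(G), \qquad j \in J.
\end{equation}
\end{itemize}
Put $\Gamma = 1 + \sup_{|Q| \leq 1} \big( |v_Q|/|G| + \sum_j |b_{Q,j}/a_j| \big)$. Then
$$(d_J - 2n - 2 - \dim S'')\, \NN(G) \leq \sum_{j \in J} \NN(a_j) + (n+1) \langle \log\Gamma \rangle + C_P.$$
\end{prop}

\begin{proof}
Write $T = \NN(G)$ and $V = \C^{n+1} \oplus \C^J \oplus S''$. For $z \in \Dbar$, define $\pi_z \colon V \to \C^J$ and $\mathrm{ev}_z \colon S_J \to \C^J$ by
$$\pi(v,b,R) = \big(dU_j(G)v + W_jb_j + R_j(G)\big)_j, \qquad \mathrm{ev}(Q) = \big(Q_j(G)\big)_j.$$
For $Q \in S'$ and $R \in S''$, put $\iota^0(Q+R) = (v_Q, b_Q, R)$ and $E(Q+R) = E_Q$. By (\ref{eq:Variation}), the holomorphic family of linear maps $\iota = \iota^0 \circ (\mathrm{Id} + E)^{-1} \colon S_J \to V$ satisfies
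\begin{equation} \label{eq:Lift}
\pi \circ \iota = \mathrm{ev}.
\end{equation}
In particular, each $\pi_z$ is onto, and its kernel $\mathcal{K}_z$ has dimension $r = n+1+\dim S''$.

At points $z$ where no $a_j$ vanishes, we give $V$ and $\C^J$ the norms
$$\Vert (v,b,R) \Vert^2 = \frac{|v|^2}{|G|^2} + \sum_j \frac{|b_j|^2}{|a_j|^2} + |R|^2, \qquad \Vert t \Vert^2 = \sum_j \frac{|t_j|^2}{|G|^{2d_j}}.$$
In the corresponding orthonormal coordinates, $\pi$ is the map $(v,t,R) \mapsto (dU_j(x)v + U^\sharp_j(x)t_j + R_j(x))_j$, where $x = G/|G|$. Compare this with (\ref{eq:Transverse}). If $\epsilon_P$ is small, then $\Vert \pi \Vert \leq C_P$, and $\pi$ has a right inverse of norm at most $C_P$ with values in $\C^{n+1} \oplus \C^J$.

\smallskip
\emph{Claim.} For each unit vector $(v,b,R) \in \mathcal{K}_0$, there is a holomorphic section $s$ of $\mathcal{K}$ with $s(0) = (v,b,R)$ such that, on $\partial\D$, we have $\Vert s \Vert \leq C_P\, e^T\, \Gamma$ and the $S''$-component of $s$ has norm at most $C_P\, e^T$.

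\smallskip
Choose a matrix $\xi$ of operator norm at most $1$ with $\xi G(0) = v$, and put $t_j = b_j/a_j(0)$. The section $\widetilde{s} = (\xi G, (t_ja_j)_j, R)$ has the required value at $0$, and has bounded norm. It satisfies $\pi(\widetilde{s}) = \mathrm{ev}(Q)$, where $Q \colon \Dbar \to S_J$ is given by
$$Q_j(z)(x) = dU_j(z)(x)\, \xi x + t_j\, U^\sharp_j(z)(x) + R_j(x).$$
Note that $|Q| \leq C_P$, and that each form $Q_j(0)$ vanishes at $G(0)$. Choose unitary coordinates $x_0, \ldots, x_n$ in which $G(0) = (|G(0)|, 0, \ldots, 0)$. We may then write $Q_j(0) = \sum_{i \geq 1} x_iR_{ij}$, where the forms $R_{ij}$ have norm at most $C_P$. Let $g$ be holomorphic on $\Dbar$ with $\mathrm{Re}\, g = \log|G|$ on $\partial\D$, and define $H \colon \Dbar \to S_J$ by
$$H_j(z) = \frac{e^{g(0) - g(z)}}{|G(0)|} \sum_{i \geq 1} \big(G_0(z)\, x_i - G_i(z)\, x_0\big) R_{ij}.$$
Then $\mathrm{ev}(H) = 0$ and $H(0) = Q(0)$, while $|H| \leq C_P\, e^T$ on $\partial\D$. By (\ref{eq:Lift}), the section $s = \widetilde{s} - \iota(Q - H)$ lies in $\mathcal{K}$, and $s(0) = \widetilde{s}(0)$. Since $\Vert \iota \Vert \leq 2\Gamma$, and the $S''$-component of $\iota$ has norm at most $2$, the claim follows.

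\smallskip
Apply the claim to an orthonormal basis of $\mathcal{K}_0$ to obtain $s_1, \ldots, s_r$. Let $z \in \partial\D$ be a point where no $a_j$ vanishes. The subspace $\mathcal{K}'_z = \mathcal{K}_z \cap (\C^{n+1} \oplus \C^J)$ has dimension $n+1$. The bounded right inverse of $\pi$ shows that the distance from any $(v,b,R) \in \mathcal{K}_z$ to $\mathcal{K}'_z$ is at most $C_P|R|$. Hence, in an orthonormal basis of $\mathcal{K}_z$ adapted to $\mathcal{K}'_z$, the matrix of $s_1, \ldots, s_r$ has $n+1$ rows bounded by $C_Pe^T\Gamma$, and its other rows are bounded by $C_Pe^T$. Therefore,
\begin{equation} \label{eq:Wedge}
\Vert s_1 \wedge \cdots \wedge s_r \Vert \leq C_P\, e^{rT}\, \Gamma^{n+1} \quad \text{on } \partial\D.
\end{equation}

Since each $\pi_z$ is onto, there is a holomorphic function $\Delta$ on $\Dbar$ such that
$$\det(s_1, \ldots, s_r, e_1, \ldots, e_{|J|}) = \Delta \cdot \det(\pi e_1, \ldots, \pi e_{|J|}) \quad \text{for all } e_i \in V.$$
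Taking the $e_i$ to be an orthonormal basis of $\mathcal{K}_z^\perp$, we see that $|\Delta|$ agrees with
$$\Vert s_1 \wedge \cdots \wedge s_r \Vert\; |G|^{n+1-d_J} \prod_j |a_j|$$
up to a factor between $1/C_P$ and $C_P$. The inequality $\log|\Delta(0)| \leq \langle \log|\Delta| \rangle$ and (\ref{eq:Wedge}) now give
$$(d_J - n - 1)\, T \leq \sum_j \NN(a_j) + rT + (n+1)\langle \log\Gamma \rangle + C_P. \qedhere$$
\end{proof}

\section{A quantitative Sard lemma} \label{sec:Sard}

We next bound the measure of the parameters at which a polynomial system has a nearly rigid solution. As in Yomdin's work \cite{Yomdin}, the bound is independent of the coefficients. It is essential for us that it is exponential only in the number of \emph{non-linear} unknowns.

\begin{defn}
Let $\Phi \colon \R^p \times \R^N \times \R^{N'} \to \R^L$ have the form
$$\Phi(a,x,y) = \Phi_0(a,x) + M(a,x)\, y,$$
where $\Phi_0$ and the matrix $M$ are polynomials of degree at most $k$, and $k, p, N \geq 1$. Given $\gamma > 0$, we say that $a \in \R^p$ is \emph{$\gamma$-rigid} if there is an $x$ with $|x| \leq 1$ such that:
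\begin{enumerate}[(i)]
\item the equation $\Phi(a,x,\cdot) = 0$ is solvable, and its solution $y$ of least norm has $|y| \leq 1$;
\item every $(\dot{a}, \dot{x}, \dot{y}) \in \ker d\Phi_{(a,x,y)}$ satisfies $|\dot{a}| \leq \gamma\, |(\dot{x}, \dot{y})|$.
\end{enumerate}
\end{defn}

\begin{lem} \label{lem:Sard}
Let $m$ be an integer with $m \geq 4k$ and $m \geq (4k+3p)L/N$. The set of $\gamma$-rigid parameters has Lebesgue measure at most
$$\big(15\sqrt{p}\; (N+N'+L)\, \gamma\big)^p\, (6m^3)^{N+p}.$$
\end{lem}

\begin{proof}
The plan is to select a nearly rigid approximate solution for each parameter by minimizing a function, and then to bound the volume of the selection by B\'{e}zout's theorem.

\smallskip
\emph{Step 1: The function.} Fix $s > 0$. Define smooth functions $\kappa \in \R^L$ and $y \in \R^{N'}$ of $(a,x)$ by
\begin{equation} \label{eq:Kappa}
\mathcal{R}(a,x,\kappa) := (s^2 + MM^t)\kappa + \Phi_0 = 0, \qquad y = M^t\kappa.
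\end{equation}
Then $\Phi(a,x,y) = -s^2\kappa$. For a $p \times L$ matrix $\lambda$, put
$$\Psi = |x|^2 + |y|^2 + |s\kappa|^2 + \frac{|s\lambda|^2 + |\lambda\, \partial_{x,y}\Phi|^2}{p\gamma^2} + 100\, |\lambda\, \partial_a\Phi - \mathrm{Id}|^2.$$
Here the partial derivatives of $\Phi$ are evaluated at $(a,x,y)$, and matrices carry the Hilbert--Schmidt norm. We regard $\Psi$ as a polynomial in $(a,x,\kappa,\lambda)$, and write $\widetilde{\Psi}(a,x,\lambda)$ for the result of eliminating $\kappa$ by (\ref{eq:Kappa}). Let $\mathcal{E}_s = \{a \colon \inf_{x,\lambda} \widetilde{\Psi} < 4\}$.

Suppose that $a$ is $\gamma$-rigid, with witness $x$ and least-norm solution $y_0$. By (ii), there is a linear map $\Lambda$ of operator norm at most $\gamma$ such that $\dot{a} - \Lambda(\dot{x},\dot{y})$ vanishes on $\ker d\Phi$. This expression therefore equals $\lambda\, d\Phi$ for some $\lambda$. That is, $\lambda\, \partial_a\Phi = \mathrm{Id}$ and $|\lambda\, \partial_{x,y}\Phi|^2 \leq p\gamma^2$ at $(a,x,y_0)$. Moreover, $y_0 = M^t\kappa_0$ for some $\kappa_0$, so that $\kappa = (s^2 + MM^t)^{-1}MM^t\kappa_0$. As $s \to 0$, the vector $\kappa$ stays bounded and $y \to y_0$. Hence $a \in \mathcal{E}_s$ for all small $s$. By Fatou's lemma, it is enough to prove the stated bound for each $\mathcal{E}_s$.

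\smallskip
\emph{Step 2: The selection.} By Sard's theorem, the map $(a,x,\lambda) \mapsto \nabla_{x,\lambda}\widetilde{\Psi}$ has regular values $t$ arbitrarily close to $0$. Since $\widetilde{\Psi}$ dominates a positive multiple of $|(x,\lambda)|^2$, we may choose $t$ so that $|t \cdot (x,\lambda)| \leq \frac{1}{100}(1 + \widetilde{\Psi})$ everywhere. Then
$$\Sigma = \{(a,x,\lambda) \colon \nabla_{x,\lambda}\widetilde{\Psi} = t,\ \widetilde{\Psi} < 5\}$$
is a $p$-manifold. For $a \in \mathcal{E}_s$, the function $\widetilde{\Psi} - t \cdot (x,\lambda)$ attains its minimum over $(x,\lambda)$, and does so at a point of $\Sigma$. So the projection $a \colon \Sigma \to \R^p$ covers $\mathcal{E}_s$.

Let $\Upsilon = (x,y,s\kappa) \colon \Sigma \to \R^{N+N'+L}$, so that $|\Upsilon| < \sqrt{5}$. Differentiating $\Phi = -s^2\kappa$ along $\Sigma$ gives
$$(\lambda\, \partial_a\Phi)\, \dot{a} = -(\lambda\, \partial_{x,y}\Phi)(\dot{x},\dot{y}) - (s\lambda)(s\dot{\kappa}).$$
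Since $\widetilde{\Psi} < 5$, it follows that $|\dot{a}| \leq 3\sqrt{p}\, \gamma\, |\dot{\Upsilon}|$. Let $\Upsilon_I \colon \Sigma \to \R^p$ run over the choices of $p$ coordinates of $\Upsilon$. By the area formula,
\begin{equation} \label{eq:Area}
|\mathcal{E}_s| \leq (3\sqrt{p}\, \gamma)^p \sum_I \int_\Sigma |\det d\Upsilon_I| \leq (3\sqrt{p}\, \gamma)^p\, (N+N'+L)^p\, 5^p\, \mathcal{B},
\end{equation}
where $\mathcal{B}$ bounds the cardinality of the regular fibers of the maps $\Upsilon_I$.

\smallskip
\emph{Step 3: The count.} Introduce a multiplier $\theta \in \R^L$. The fiber of $\Upsilon_I$ over a regular value $b$ consists of solutions of the square polynomial system
$$\mathcal{R} = 0, \qquad \partial_\lambda\Psi = t_\lambda, \qquad \partial_\kappa\Psi + (s^2 + MM^t)\theta = 0, \qquad \partial_x\Psi + \theta \cdot \partial_x\mathcal{R} = t_x, \qquad \Upsilon_I = b$$
in $(a,x,\kappa,\lambda,\theta)$. The first and third equations determine $(\kappa,\theta)$ with invertible Jacobian, and eliminating $(\kappa,\theta)$ leaves $\nabla_{x,\lambda}\widetilde{\Psi} = t$, $\Upsilon_I = b$. So these solutions are non-degenerate, and hence are isolated complex solutions.

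Give the variables $(a,x)$, $\kappa$, $\lambda$, $\theta$ the weights $1$, $m$, $m^2$, $m^3$. Then $\Psi$ has weighted degree at most $2m^2 + 2m + 4k$. The five groups contain $L$, $pL$, $L$, $N$, $p$ equations, of weighted degrees at most
$$m + 2k, \qquad m^2 + 3m, \qquad m^3 + 2k, \qquad 2m^3, \qquad 2m^3.$$
The number of isolated solutions is at most the product of the weighted degrees divided by the product of the weights. (Replace each variable of weight $w$ by a generic constant plus the $w$th power of a new variable, and apply B\'{e}zout's theorem.) Thus, we may take
$$\mathcal{B} = \Big(1 + \frac{2k}{m}\Big)^{2L} \Big(1 + \frac{3}{m}\Big)^{pL} (2m^3)^{N+p} \leq e^N (2m^3)^{N+p} \leq (6m^3)^{N+p}.$$
Substituting into (\ref{eq:Area}) completes the proof.
\end{proof}

\section{The local estimate} \label{sec:Local}

In this section, we combine the two previous results. Throughout, $J$ is fixed and $j$ ranges over $J$. Our main task is to prove:

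\begin{prop} \label{prop:Basic}
For almost every $P \in S_J$, the following holds for all large integers $K$. Let $f \colon \Dbar_{32} \to \CP^n$ be holomorphic, with lift $F$ and with $T(0,32) \leq K$.
\begin{enumerate}[(a)]
\item If $f$ lies in $X_J$, then $d_J\, T(0,1) \leq 8n\eta K$.
\item Suppose $\sum_j h_j(f(0)) \leq K$. Let $W_j$ be monic polynomials with zeros in $\Dbar_{1/3}$, such that $W_j$ divides both $P_j(F)$ and its derivative, and $\sum_j \deg W_j \leq 10n\eta K$. Then
$$d_J\, T(0,1) \leq \sum_j \NN\big(P_j(F)/W_j\big) + 8n\eta K.$$
\end{enumerate}
\end{prop}

Neither the hypotheses nor the conclusions depend on the choice of lift. In \S\ref{sub:Models}, we replace $f$ by an exact solution of a polynomial system. In \S\ref{sub:Flexible}, we show that for almost every $P$, such solutions follow most deformations of $P$. The proposition is proved in \S\ref{sub:Proof}.

\subsection{Polynomial models} \label{sub:Models}

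Let $C_2$ be the absolute integer constant determined in Lemma \ref{lem:Model}, and let $\Vert \cdot \Vert_2$ be the $L^2$ norm for the probability measure on $\partial\D$.

\begin{defn}
A \emph{model of kind (b)} at level $K$ is specified by weights $w, w_j, w_j' \in \mathcal{W}$ and integers $k_j \geq 0$ with $\sum k_j \leq 10n\eta K$. Its unknowns $x = (G,(W_j))$ and $y = (u,(A_j),(B_j))$ are the following polynomials in $z$:
$$\begin{tabular}{| c | c | c | c |} \hline
Unknown & Values in & Degree at most & Norm \\ \hline \hline
$G$ & $\C^{n+1}$ & $C_2\eta K$ & $\Vert e^{-K(w+1)}G \Vert_2$ \\ \hline
$W_j$ & $\C$ & $k_j$ & $\Vert e^{-K(w_j+1)}W_j \Vert_2$ \\ \hline
$u$ & $S_J$ & $d^{13}K$ & $\Vert e^{3\eta K}u \Vert_2$ \\ \hline
$A_j$ & $\C$ & $d^{13}K$ & $\Vert e^{-K(w_j'+1)}A_j \Vert_2$ \\ \hline
$B_j$ & $\C$ & $d^{13}K$ & $\Vert e^{-d^2K}B_j \Vert_2$ \\ \hline
\end{tabular}$$
The norms $|x|$ and $|y|$ are the Hilbert direct sums. Writing $Z_j = (P_j + u_j)(G)$, the equations of the model are
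$$\Phi(P,x,y) := \big(Z_j - W_jA_j,\ \ Z_j' - W_jB_j\big)_j = 0.$$
A \emph{model of kind (a)} is specified by $w \in \mathcal{W}$ alone. It has $x = G$ and $y = u$ as above, and $\Phi = (Z_j)_j$.
\end{defn}

In both cases $\Phi$ is affine in $y$, with coefficients of degree at most $d+1$ in $(P,x)$. The number of models at level $K$ is bounded by a polynomial in $K$.

\begin{lem} \label{lem:Model}
Let $P \in S_J$, and let $K$ be large. In case (a) or (b) of Proposition \ref{prop:Basic}, some model of the same kind has a solution with $|x|, |y| \leq 1$. Moreover, there are a lift $F$ of $f$ and a holomorphic $U^\sharp \colon \Dbar \to S_J$ such that, on $\Dbar$,
$$U^\sharp_j(G) = P_j(F), \qquad |U^\sharp - P| \leq e^{-K}, \qquad \tfrac{1}{2}|F| \leq |G| \leq 2|F|.$$
The weight $w$ fits $G$. In case (b), the $W_j$ are the given polynomials, $w_j$ fits $W_j$, and $w_j'$ fits $a_j := P_j(F)/W_j$.
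\end{lem}

\begin{proof}
Choose the lift with $|F| = 1$ on $\partial\D_{32}$. Then $|F| \leq 1$ and $|F(0)| \geq e^{-K}$. For the construction, we use unitary coordinates $x_0, \ldots, x_n$ in which all $|F_i(0)|$ are equal, and hence at least $e^{-2K}$.

By Jensen's formula, $F_i$ has at most $3K$ zeros in $\D_{16}$. Let $\Pi_i$ be the monic polynomial with these zeros, and write $F_i = \Pi_ie^{g_i}$ on $\D_{16}$, with $|\mathrm{Im}\, g_i(0)| \leq \pi$. Since $|\Pi_i| \geq 1$ on $\partial\D_{32}$, we have $\mathrm{Re}\, g_i \leq 0$. Also $\mathrm{Re}\, g_i(0) \geq -CK$. The Borel--Carath\'{e}odory inequality gives $|g_i| \leq CK$ on $\Dbar_8$. Therefore, a Taylor polynomial $p_i$ of $e^{g_i}$, of degree at most $C\eta K$, satisfies $|p_ie^{-g_i} - 1| \leq e^{-4\eta K}$ on $\Dbar_4$.

Put $G_i = \Pi_ip_i$. Its degree is at most $C_2\eta K$, where $C_2$ is absolute and independent of $C_1$. On $\Dbar_4$, we have $F = \Theta G$ for a holomorphic diagonal matrix $\Theta$ with $\Vert \Theta - \mathrm{Id} \Vert \leq 2e^{-4\eta K}$. Setting $U^\sharp(z) = P \circ \Theta(z)$, we get
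$$U^\sharp_j(G) = P_j(F), \qquad |U^\sharp - P| \leq C_P\, e^{-4\eta K} \quad \text{on } \Dbar_4.$$
Lemma \ref{lem:Weights} provides $w$. It remains to replace $U^\sharp$ by a polynomial without destroying the equations. Put $\ell = d^{12}K$.

\smallskip
\emph{Case (b).} Recall that $\deg W_j \leq dK$. By (\ref{eq:FMT}), we have $-\log|W_j(0)| = \NN(W_j) \leq \NN(P_j(F)) \leq CdK$. Also $|a_j(0)| \geq |P_j(F(0))| \geq e^{-CdK}$. Both $W_j$ and $a_j$ are bounded by $e^{CdK}$ on $\D_2$, since $|W_j| \geq 1$ on $\partial\D_2$. So Lemma \ref{lem:Weights} provides $w_j$ and $w_j'$. Take $k_j = \deg W_j$.

Let $P_j + u_j$ be the polynomial given by Lemma \ref{lem:Hermite} for $g = U^\sharp_j$ and $\Pi = W_j^2$. Then
$$Z_j = P_j(F) + W_j^2\rho_j, \qquad |\rho_j| \leq e^{CdK}2^{-\ell} \ \text{ on } \Dbar_2,$$
with $\rho_j$ holomorphic. Hence $A_j = Z_j/W_j$ and $B_j = Z_j'/W_j$ are polynomials. Using $w_j' \geq -d^{11}$ and Cauchy's estimate, we have on $\partial\D$
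$$|u| \leq C_P\, e^{-4\eta K}, \qquad |A_j| \leq |a_j| + |W_j\rho_j| \leq 2e^{Kw_j'}, \qquad |B_j| \leq e^{CdK}.$$
The degrees are within the allowed range, and $|x|, |y| \leq 1$ for large $K$.

\smallskip
\emph{Case (a).} Factor the polynomial $G_0$ as $\Pi\, O$, where $\Pi$ is monic and its zeros are those of $G_0$ in $\Dbar_3$. Then $\deg\Pi \leq 3K$, $|O| \leq 2$ on $\Dbar_4$, and $|O(0)| \geq e^{-CK}$. By Harnack's inequality on $\D_3$, we have $|O| \geq e^{-CK}$ on $\Dbar_2$.

Let $\widetilde{U}_j$ be the polynomial given by Lemma \ref{lem:Hermite} for $U^\sharp_j$ and $\Pi^{d_j}$. Since $U^\sharp_j(G) = 0$, we have $\widetilde{U}_j(G) = \Pi^{d_j}\rho_j$ for a polynomial $\rho_j$ with $|\rho_j| \leq e^{CdK}2^{-\ell}$ on $\Dbar_2$. Let $o_j$ be the Taylor polynomial of $O^{-d_j}$ of degree $\ell$, so that $|o_jO^{d_j} - 1| \leq e^{CdK}2^{-\ell}$ on $\Dbar$. Define $u$ by
$$P_j + u_j = o_j\, \big(O^{d_j}\, \widetilde{U}_j - \rho_j\, x_0^{d_j}\big).$$
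Then $Z_j = 0$ identically, $\deg u \leq d^{13}K$, and $|u| \leq C_P\, e^{-4\eta K}$ on $\Dbar$. Again $|x|, |y| \leq 1$ for large $K$.
\end{proof}

\subsection{Generic flexibility} \label{sub:Flexible}

\begin{lem} \label{lem:Flexible}
If the absolute constant $C_1$ is large enough, then the following holds for almost every $P \in S_J$ and all large $K$. Suppose that a model at level $K$ has a solution with $|x|, |y| \leq 1$. Keeping $x$ fixed, replace $y$ by the solution of least norm. Then there are a subspace $S' \subset S_J$ of complex codimension less than $n\eta$, and a complex-linear map $Q \mapsto (\dot{x}_Q, \dot{y}_Q)$ on $S'$ of norm at most $e^{(\eta+1)K}$, such that
$$d\Phi_{(P,x,y)}(Q, \dot{x}_Q, \dot{y}_Q) = 0.$$
\end{lem}

\begin{proof}
Let $S^\flat$ be the projection of $\ker d\Phi$ to $S_J$. For $Q \in S^\flat$, let $(\dot{x}_Q,\dot{y}_Q)$ be the vector of least norm that completes $Q$ to an element of the kernel. It is linear in $Q$. Let $S' \subset S^\flat$ be spanned by the singular vectors of this linear map with singular value at most $e^{(\eta+1)K}$, and let $S''$ be the orthogonal complement of $S'$ in $S_J$. Then
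$$|\mathrm{pr}_{S''}Q| \leq e^{-(\eta+1)K}\, |(\dot{x},\dot{y})| \quad \text{for all } (Q,\dot{x},\dot{y}) \in \ker d\Phi.$$

Suppose that $\dim S'' \geq n\eta$. By the Cauchy--Binet formula, there is a subspace spanned by $n\eta$ of the monomial basis vectors on which $|Q| \leq C'|\mathrm{pr}_{S''}Q|$, where $C'$ depends only on $\dim S_J$. Regard the corresponding coefficients of $P$ as a parameter $a \in \R^p$, with $p = 2n\eta$, and freeze the other coefficients. Once $e^K \geq C'$, the parameter $a$ is $e^{-\eta K}$-rigid.

We apply Lemma \ref{lem:Sard} with $k = d+1$. For $K \geq d$, the real dimensions of the spaces of unknowns $x$, of unknowns $y$, and of equations satisfy
$$K \leq N \leq Cn\eta K, \qquad N' = O(K), \qquad L \leq d^{15}K,$$
where the implied constant depends on $n$ and $d$. Since $p \leq d$, we may take $m = d^{17}$. So the $e^{-\eta K}$-rigid parameters have measure at most
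$$O(K^p)\, \exp\big(-2n\eta^2K + Cn\eta K\log d\big).$$
Here $C$ is absolute and independent of $C_1$. We fix $C_1 \geq \max(C,12)$, so that the bound is $O(K^pe^{-K})$.

This estimate is uniform in the frozen coefficients, and the sets involved are semi-algebraic, hence measurable. There are polynomially many models at level $K$, and boundedly many choices of monomials. By Fubini's theorem, the set of $P$ in a fixed ball for which the conclusion fails at level $K$ has measure at most $K^{O(1)}e^{-K}$. The Borel--Cantelli lemma completes the proof.
\end{proof}

\subsection{Proof of the local estimate} \label{sub:Proof}

\begin{proof}[Proof of Proposition \ref{prop:Basic}]
Let $P$ be transverse and satisfy Lemma \ref{lem:Flexible}. Take the model, $x$, $F$ and $U^\sharp$ from Lemma \ref{lem:Model}. Then take $y$, $S'$ and $(\dot{x}_Q,\dot{y}_Q)$ from Lemma \ref{lem:Flexible}. We drop the subscript $Q$ from the components of the variation. Put $U = P + u$. The variation of $Z_j = U_j(G)$ is
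\begin{equation} \label{eq:Zdot}
\dot{Z}_j = (Q + \dot{u})_j(G) + dU_j(G)\, \dot{G}.
\end{equation}
A polynomial of degree at most $d^{13}K$ is bounded on $\Dbar$ by $\sqrt{d^{13}K + 1}$ times its $L^2$ norm. So for large $K$, we have $|U - P| \leq \epsilon_P$ and $|\dot{u}| \leq \frac{1}{2}|Q|$ on $\Dbar$.

In case (a), we have $\dot{Z}_j = 0$, and we set $W_j = 0$, $a_j = 1$ and $b_{Q,j} = 0$.

In case (b), we claim that $W_j$ divides $\dot{Z}_j$. Omitting the index $j$, the equations and their linearizations are
$$Z = WA, \qquad Z' = WB, \qquad \dot{Z} = \dot{W}A + W\dot{A}, \qquad \dot{Z}' = \dot{W}B + W\dot{B}.$$
Let $z_0$ be a zero of $W$ of order $k$, and suppose that $\dot{W}A$ has order $i < k$ there. Then $Z \not\equiv 0$, and the order $m$ of $Z$ at $z_0$ exceeds $k$. The third equation shows that $\dot{Z}$ has order $i$, and that $\dot{W}A/\dot{Z} \to 1$ at $z_0$. Since $\dot{W}B = \dot{W}A \cdot Z'/Z$, the fourth shows that $(z - z_0)\dot{Z}'/\dot{Z} \to m$. This forces $i = m$, a contradiction. The claim follows, and so
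$$b_{Q,j} := \dot{Z}_j/W_j = \dot{A}_j + A_j\dot{W}_j/W_j$$
is holomorphic.

In both cases, (\ref{eq:Zdot}) becomes (\ref{eq:Variation}) with $v_Q = -\dot{G}$ and $E_Q = \dot{u}$. So Proposition \ref{prop:Rigid} applies, and it remains to estimate $\Gamma$. On $\partial\D$, put
\begin{align*}
\Xi & = 1 + \sum_j e^{-Kw_j'}|A_j| + \sum_Q \Big( e^{-Kw}|\dot{G}| + \sum_j e^{-Kw_j}|\dot{W}_j| + \sum_j e^{-Kw_j'}|\dot{A}_j| \Big), \\
\delta & = (Kw - \log|G|) + \sum_j (Kw_j - \log|W_j|) + \sum_j (Kw_j' - \log|a_j|).
\end{align*}
Here $Q$ runs over an orthonormal basis of $S'$, and the sums over $j$ are omitted in case (a). Because the weights fit, every term of $\delta$ is non-negative and $\langle \delta \rangle \leq (2q+1)K/d \leq 3K$. We have $\Gamma \leq C_P\, \Xi^2e^\delta$ and $\Vert \Xi \Vert_2 \leq C_P\, e^{(\eta+2)K}$. By concavity of the logarithm,
$$\langle \log\Gamma \rangle \leq (2\eta + 7)K + C_P \leq 3\eta K.$$
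Finally, $|\NN(G) - T(0,1)| \leq \log 4$ and $T(0,1) \leq K$. Proposition \ref{prop:Rigid} therefore gives
$$d_J\, T(0,1) - \sum_j \NN(a_j) \leq (2n + 2 + n\eta)K + 3(n+1)\eta K + C_P \leq 8n\eta K. \qedhere$$
\end{proof}

We can now remove the restriction on the degrees of the $W_j$.

\begin{thm}[Local estimate] \label{thm:Local}
For almost every $P = (P_1, \ldots, P_q)$, there is $K_0 \geq 1$ such that the following holds for every non-empty $J$. Let $f$ be holomorphic on the closure of $\D(z,96r)$, and suppose that $T(z,96r) \geq K_0$.
\begin{enumerate}[(a)]
\item If $f$ lies in $X_J$, then $d_J\, T(z,r) \leq 18n\eta\, T(z,96r)$.
\item If $f$ does not lie in $X$, and if $\sum_{j \in J} h_j(f(z)) \leq T(z,96r)$, then
$$d_J\, T(z,r) \leq \Nbar(z,r) + 18n\eta\, T(z,96r).$$
\end{enumerate}
\end{thm}

\begin{proof}
After an affine change of variable, $z = 0$ and $r = \frac{1}{3}$. Let $K = \lceil T(0,32) \rceil$. Part (a) follows at once from Proposition \ref{prop:Basic}(a).

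For (b), let $(W_j)$ be any family allowed in Proposition \ref{prop:Basic}(b). Combining that result with (\ref{eq:FMT}) gives
\begin{equation} \label{eq:Multiple}
\sum_j \deg W_j \leq \sum_j \NN(W_j) \leq 8n\eta K + K + C_P \leq 9n\eta K,
\end{equation}
where the first inequality holds because $\log 3 > 1$. Let $W_j^{\max}$ be the monic polynomial that vanishes to order $m-1$ at each zero of $P_j(F)$ of order $m$ in $\Dbar_{1/3}$, and nowhere else. If $\sum \deg W_j^{\max} \geq 10n\eta K$, we could choose divisors $W_j$ of total degree exactly $10n\eta K$, contradicting (\ref{eq:Multiple}). So (\ref{eq:Multiple}) applies to $(W_j^{\max})$.

Now apply Proposition \ref{prop:Basic}(b) to $f(\cdot/3)$, with all $W_j = 1$. By (\ref{eq:Multiple}), ignoring multiplicities lowers its counting term by at most $9n\eta K$. Hence $d_J\, T(0,\frac{1}{3}) \leq \Nbar(0,\frac{1}{3}) + 17n\eta K$, which proves (b) when $K_0$ is large.
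\end{proof}

\section{The second main theorem and consequences} \label{sec:SMT}

From now on, $P$ satisfies Theorem \ref{thm:Local}. That theorem is useful at centers that are not too close to $X$, and at radii where $T$ does not grow too fast. In \S\ref{sub:Ahlfors}, we show that the remaining centers carry little area, and we dispose of them by a maximum principle. In \S\ref{sub:Entire} and \S\ref{sub:Schwarz}, we deduce Theorems \ref{thm:Main1} and \ref{thm:Main3}.

\subsection{The Ahlfors inequality} \label{sub:Ahlfors}

\begin{lem} \label{lem:Strata}
If $d_J > \tau$, then $X_J$ contains no non-constant entire curve.
\end{lem}

\begin{proof}
Otherwise, by Brody's lemma, it contains one with bounded derivative. Then $T(0,r) \to \infty$ and $T(0,r) = O(r^2)$. So there are arbitrarily large $r$ with $T(0,96r) \leq 96^3\, T(0,r)$. Theorem \ref{thm:Local}(a) gives $d_J \leq \tau$.
\end{proof}

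\begin{prop} \label{prop:Weighted}
Let $\chi(z) = 1 - |z|^2$. Every holomorphic $f \colon \Dbar \to \CP^n$ not lying in $X$ satisfies
$$(d - \sigma)\int_\D \chi\, d\mu_f \leq \int_\D \chi\, d\nu_f + \frac{1}{2}\mu_f(\D) + C_P.$$
\end{prop}

\begin{proof}
Write $\mu = \mu_f$, $\nu = \nu_f$, $\alpha = \mu(\D)$ and $\epsilon = \frac{1}{8d}$.

\smallskip
\emph{Step 1: Centers close to $X$.} Let $Y$ be the union of the $X_J$ with $d_J > \tau$. By Lemma \ref{lem:Strata}, we may apply Lemma \ref{lem:NoMass} to $Y$. It gives an open set $\mathcal{U} \supset Y$, independent of $f$, such that $\Omega_1 = \Dbar_{1-\epsilon} \cap f^{-1}(\mathcal{U})$ has $\mu(\Omega_1) \leq \epsilon\alpha + C_P$. By compactness, there is $K_1 \geq K_0$, independent of $f$, such that
\begin{equation} \label{eq:Far}
\sum_{j \,\colon\, h_j(x) > K_1/q} d_j \leq \tau \quad \text{for all } x \notin \mathcal{U}.
\end{equation}

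\smallskip
\emph{Step 2: Centers with no good radius.} Put $r_i = \epsilon\, 96^{-i}$ and $T_i(z) = T(z,r_i)$. Let $\Omega_2$ be the set of $z \in \Dbar_{1-\epsilon}$ for which no $i \geq 1$ satisfies
\begin{equation} \label{eq:Doubling}
T_i(z) \geq K_1 \quad \text{and} \quad T_{i-1}(z) \leq 96^3\, T_i(z).
\end{equation}
For $z \in \Omega_2$, we have $T_i \leq \max(K_1, 96^{-3}T_{i-1})$ for all $i \geq 1$. Since $T_0 \leq T_1 + \alpha\log 96$, this gives $T_0 \leq C(K_1 + \alpha)$, and then
$$\mu(\D(z,r_{i+1})) \leq T_i \leq C(K_1 + 96^{-3i}\alpha).$$
We can cover $\Omega_2$ by $Cr_{i+1}^{-2}$ such disks. Hence $\mu(\Omega_2) \leq C\epsilon^{-2}(96^{2i}K_1 + 96^{-i}\alpha)$. Choosing $i$ in terms of $\epsilon$, we get $\mu(\Omega_2) \leq \epsilon\alpha + C_P$.

On the annulus $\D \setminus \Dbar_{1-\epsilon}$, we have $\chi \leq 2\epsilon$. By outer regularity, there is thus an open set $\Omega \subset \D$ containing this annulus, $\Omega_1$ and $\Omega_2$, such that
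\begin{equation} \label{eq:BadMass}
\int_\Omega \chi\, d\mu \leq 4\epsilon\alpha + C_P.
\end{equation}

\smallskip
\emph{Step 3: The maximum principle.} Consider the following signed measure on $\D$ and its Green potential:
$$\beta = (d - \sigma)\mu - \nu - d \cdot \mu|_\Omega, \qquad v(z) = \int_\D \log\Big|\frac{1 - \overline{w}z}{z - w}\Big|\, d\beta(w).$$
Since $\mu$ has bounded density and $\nu$ has finite support, $v$ is upper semicontinuous and tends to zero at $\partial\D$. Since $\beta \leq 0$ on $\Omega$, the function $v$ is subharmonic there.

We claim that $v \leq 0$. If not, then $v$ attains a positive maximum on a compact subset of $\D$. Let $z$ be a point of this subset of largest modulus. Then $v$ is not constant near $z$, so $z \notin \Omega$. Choose $i$ as in (\ref{eq:Doubling}), and put $r = r_i$. Since $v(z)$ is at least the mean of $v$ over $\partial\D(z,r)$,
\begin{equation} \label{eq:AtMax}
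0 \leq \int \log^+\frac{r}{|w-z|}\, d\beta(w) \leq (d - \sigma)\, T(z,r) - \Nbar(z,r).
\end{equation}
On the other hand, let $J = \{j \colon h_j(f(z)) \leq K_1/q\}$. Since $z \notin \Omega_1$, we have $d_J \geq d - \tau$ by (\ref{eq:Far}). Also $\sum_{j \in J} h_j(f(z)) \leq K_1 \leq T(z,96r)$. So Theorem \ref{thm:Local}(b) and (\ref{eq:Doubling}) give
$$(d - \tau)\, T(z,r) \leq \Nbar(z,r) + \tau\, T(z,r).$$
As $\sigma > 2\tau$ and $T(z,r) > 0$, this contradicts (\ref{eq:AtMax}). The claim follows.

Finally, the integral of the Green function over $z \in \D$ is $\frac{\pi}{2}\chi(w)$. Integrating $v \leq 0$ therefore gives $\int \chi\, d\beta \leq 0$. Together with (\ref{eq:BadMass}) and $4\epsilon d = \frac{1}{2}$, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main2}]
Let $r = \frac{1}{2}(1 - \rho)$. Apply Proposition \ref{prop:Weighted} to $z \mapsto f(w + rz)$, integrate over $|w| < \rho + r$, and divide by $\int_{\D_r}\chi(z/r) = \frac{\pi}{2}r^2$. The result is
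\begin{equation} \label{eq:Ahlfors}
(d - \sigma)\, \mu_f(\D_\rho) \leq \nu_f(\D) + \mu_f(\D) + \frac{C_P}{(1-\rho)^2}.
\end{equation}
Since $\sigma \leq C_0\, n\log d$, the theorem follows.
\end{proof}

\subsection{Entire curves} \label{sub:Entire}

\begin{proof}[Proof of Theorem \ref{thm:Main1}]
Write $T_*(r) = T_f(r) - T_f(1)$ and $\Nbar_f(r) = \sum_j \Nbar_f(r,X_j)$. Apply (\ref{eq:Ahlfors}) to $z \mapsto f(Rz)$, and integrate against $dR/R$ over $[1,r]$. For all $r > 1$ and $0 < \rho < 1$, we obtain
\begin{equation} \label{eq:Integrated}
(d - \sigma)\, T_*(\rho r) \leq \Nbar_f(r) + T_*(r) + \frac{C_P\log r}{(1-\rho)^2}.
\end{equation}

Suppose first that $f$ is transcendental. Then $\psi(t) = T_*(e^t)/t$ is continuous, non-decreasing and unbounded. Take $r = e^t$ and $\rho = \exp(-\psi(t)^{-1/3})$. The last term of (\ref{eq:Integrated}) is then $O(t\, \psi(t)^{2/3}) = o(T_f(r))$.

Let $\theta = 1 + \frac{1}{2d}$, and for large $k$ let $t_k$ be the first point at which $\psi = \theta^k$. If $t_k + \theta^{-k/3} \leq t < t_{k+1}$, then $\log(\rho r) \geq t_k$, and so $\psi(\log(\rho r)) \geq \psi(t)/\theta$. The omitted values of $t$ form a set of finite measure. For the others, $T_*(\rho r) \geq (\theta^{-1} - o(1))\, T_f(r)$. Since $(d - \sigma)/\theta \geq d - \sigma - \frac{1}{2}$, we conclude that
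\begin{equation} \label{eq:Transcendental}
(d - \sigma - 2)\, T_f(r) \leq \Nbar_f(r)
\end{equation}
outside a set of finite logarithmic measure.

Now suppose that $f$ is rational, of degree $k \geq 1$. Choose $z_0$ with $f(z_0) \notin X$. The characteristic and counting functions of the curve $f(z_0 + e^z)$ are $(k + o(1))\, r/\pi$ and $(\nu_f(\C) + o(1))\, r/\pi$. So (\ref{eq:Transcendental}) gives $\nu_f(\C) \geq (d - \sigma - 2)k$. It follows that $(d - \sigma - 3)\, T_f(r) \leq \Nbar_f(r)$ for all large $r$.

Since $\sigma + 3 \leq C_0\, n\log d$, the inequality of the theorem holds in both cases. Dividing it by $T_f(r)$ and letting $r \to \infty$ gives the defect relation.
\end{proof}

\subsection{The Schwarz lemma} \label{sub:Schwarz}

\begin{proof}[Proof of Theorem \ref{thm:Main3}]
After discarding a null set, we may assume that Theorem \ref{thm:Main1} holds for every subfamily of $P$ of total degree at least $2$. Call a holomorphic curve \emph{admissible} if, for each $j$, it either lies in $X_j$ or meets it only with multiplicities $\geq m_j$.

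Suppose that $f$ is a non-constant admissible entire curve. Let $J$ be the set of $j$ for which $f$ does not lie in $X_j$. By Lemma \ref{lem:Strata}, the other components have total degree at most $\tau$. Therefore,
$$\sum_{j \in J}\Big(1 - \frac{1}{m_j}\Big)d_j > C_0\, n\log d \geq C_0\, n\log d_J.$$
But the first main theorem gives $\Theta_f(X_j) \geq 1 - \frac{1}{m_j}$ for $j \in J$. This contradicts Theorem \ref{thm:Main1} for the subfamily $J$. Thus, admissible entire curves are constant.
\begin{enumerate}[(a)]
\item Admissibility is preserved by holomorphic reparametrization and, by Hurwitz's theorem, by locally uniform limits. Now apply Brody's lemma.
\item If $g \colon \C \to M$ is holomorphic, then $\pi \circ g$ is admissible, hence constant. Since $\pi$ is finite, $g$ is constant. As $M$ is compact, it is Kobayashi hyperbolic by Brody's theorem \cite{Brody}. \qedhere
\end{enumerate}
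\end{proof}

\section{Questions}

The proof leaves several problems open.
\begin{enumerate}
\item Can $C_0\, n\log d$ be replaced by $2n$, as it can for algebraic curves \cite{Chen}, \cite{PR}? The logarithm enters our argument only through the B\'{e}zout bound of Lemma \ref{lem:Sard}.
\item Does Theorem \ref{thm:Main1} hold outside a countable union of proper subvarieties of the parameter space? Our method does not exhibit any particular $X$ for which it holds.
\item Is there an analog of Theorem \ref{thm:Main2} for generic almost K\"{a}hler calibrations? The main obstacle is that we know no substitute for the polynomial models of \S\ref{sub:Models} when the almost complex structure is not integrable.
\end{enumerate}

\end{document}
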